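# The exact free energy of the sine-Gordon model for β² < 4π

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the ground state energy of the continuum sine-Gordon model, defined by its path integral, on a circle of any length and for every $0<\beta^2<4\pi$. This proves the Destri–de Vega equation and Al. Zamolodchikov's formula for the free energy, which is the pressure of the two-dimensional two-component Coulomb gas. We deduce a mass gap, at least equal to the predicted one, above finitely many vacuum states. The starting point is the analogue of the Fyodorov–Bouchaud formula for imaginary multiplicative chaos on the circle.

## 1. Results

Remy's proof of the Fyodorov–Bouchaud formula [R] and the proof of the DOZZ formula [KRV] derive exact solutions from path integrals built with Gaussian multiplicative chaos. Both rely on conformal invariance. We treat a massive theory: the sine-Gordon model, whose interaction is an imaginary chaos. Its formal action is
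$$\int \frac1{2\beta^2}|\nabla\phi|^2-2\mu :\!\cos\phi\!:\,,\qquad \phi\in\mathbb T=\mathbb R/2\pi\mathbb Z,\quad \mu>0 .$$
Throughout,
$$g=\frac{\beta^2}{8\pi}\in(0,\tfrac12),\quad \xi=\frac g{1-g},\quad \rho=\frac{1+\xi}2,\quad \omega=\pi(1-2g),\quad q=e^{i\pi g}.$$
Wick ordering is normalised by $\langle :\!e^{i\phi(z)}\!:\,:\!e^{-i\phi(0)}\!:\rangle\sim|z|^{-4g}$ as $z\to0$. Let $E_0(R)\le E_1(R)\le\cdots$ be the eigenvalues of the Hamiltonian on a circle of length $R$, with all winding sectors included (Section 3). Put
$$M=\frac{2\,\Gamma(\xi/2)}{\sqrt\pi\,\Gamma(\rho)}\Big(\frac{\pi\mu\,\Gamma(1-g)}{\Gamma(g)}\Big)^{\rho},\qquad p=\frac{M^2}4\tan\frac{\pi\xi}2,$$
$$m_1=2M\sin\frac{\pi\xi}2,\qquad m_*=\min(M,m_1).$$

**Theorem 1 (free energy).** The pressure $\lim_{R\to\infty}-E_0(R)/R$ equals $p$. More precisely, with $\mathsf K_1$ the modified Bessel function, there is $c>0$ such that
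$$E_0(R)=-pR-\frac{2M}\pi \mathsf K_1(MR)-\frac{m_1}\pi \mathsf K_1(m_1R)+O(e^{-(m_*+c)R}).$$

Let $\mathbb J=\{\frac12,\frac32,\dots\}$ and
$$\Theta(t)=\frac1\pi\arg(1+e^{t+i\omega}),\qquad K(t)=\Theta'(t)=\frac{\sin\omega}{2\pi(\cosh t+\cos\omega)} .$$

**Theorem 2 (finite volume).** For every $R>0$ there is a unique real sequence $(\theta_j)_{j\in\mathbb J}$ with $\frac{MR}{2\pi}\sinh\rho\theta_j\sim j$ as $j\to\infty$ and
$$\sum_{l\in\mathbb J}\big[\Theta(\theta_j-\theta_l)-\Theta(-\theta_j-\theta_l)\big]=j\qquad(j\in\mathbb J).\tag{1.1}$$
The ground state energy is
$$E_0(R)=-\frac\pi{6R}-\frac{4\pi}R\sum_{j,l\in\mathbb J}\Theta(-\theta_j-\theta_l).$$
It is also given by the Destri–de Vega equations (7.2)–(7.3).

**Theorem 3 (mass gap).** There is an integer $d\ge1$ such that
$$E_{d-1}(R)-E_0(R)=O(e^{-m_*R/2}),\qquad \liminf_{R\to\infty}\big(E_d(R)-E_0(R)\big)\ge m_* .$$
If $d=1$, then $E_1(R)-E_0(R)\to m_*$.

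One expects $d=1$. I do not prove this, and I do not treat $\beta^2\ge4\pi$.

Let $X$ be the Gaussian field on $\mathbb T$ with covariance $-2g\log|e^{iu}-e^{iv}|$, and let $Y=\int_{\mathbb T}:\!e^{iX(u)}\!:du$.

**Theorem 4 (imaginary Fyodorov–Bouchaud formula).** The law of $Y$ is given by $\mathbb E\exp(2\lambda\operatorname{Re}(e^{ic}Y))=\sum_{m\in\mathbb Z}e^{imc}Z_{|m|}(\lambda)$, where
$$Z_m(\lambda)=\frac{(2\pi\lambda)^m\,\Gamma(1+gm)}{m!\,\Gamma(1+g)^m}\prod_{\Lambda}\Big(1+\Big(\frac2g\Big)^{2-2g}\frac{(2\pi\lambda)^2}{\Gamma(g)^2\,\Lambda}\Big).$$
The product runs over the eigenvalues $\Lambda$ of $-\Delta+|z|^{2/g-2}$ on $\mathbb R^2$ with angular momentum $m$.

### Previous results

The formulas for $p$, $M$ and $E_0(R)$ were predicted by Destri and de Vega [DV] and Al. Zamolodchikov [Z]. Šamaj and Travěnec [ST] applied them to the Coulomb gas. These derivations assume an exact scattering theory or the convergence of a lattice model.

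Rigorously, Fröhlich [F] proved stability for $\beta^2<4\pi$ and the scaling law $p=\text{const}\cdot\mu^{2\rho}$, with an undetermined constant. Debye screening is known for small $\beta$ [Y]. Exact formulas have been derived from the path integral at the free fermion point $\beta^2=4\pi$, by Bauerschmidt and Webb [BW] and by Bauerschmidt, Mason and Webb [BMW]. The latter paper lists a positive mass for general $\beta$ as an open problem. For the related sinh-Gordon model, a mass gap was recently proved without its value [ABBD]. To my knowledge, Theorems 1 and 2 were not known for any $\beta^2\in(0,4\pi)$.

The formula in Theorem 4 is the prediction of the ODE/IM correspondence [DT, BLZ3]. We derive it from the Jack polynomial series of Fendley, Lesage and Saleur [FLS]. Naive analytic continuation of Remy's formula does not give the law of $Y$ [AJJ].

### Method

We build a Baxter $Q$-operator directly in the continuum. Its algebra follows ideas of Baxter [B], of Bazhanov, Lukyanov and Zamolodchikov [BLZ1, BLZ2], and of work on integrable defects [BCZ, Ru].

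Physics derivations assume analytic properties of the eigenvalue of $Q$. We replace these assumptions by two Coulomb gas inequalities and a rigidity lemma, which determine the eigenvalue to all orders in $\mu$. A screening estimate extracts the energy from it. Analyticity then gives the result for all $\mu$.

Until Section 8 we take $R=2\pi$. Constants $C$ may depend on $g$ and on the order of an expansion.

## 2. The Coulomb gas on the circle

### 2.1. Basic bounds

A configuration is a finite sum $\mathbf z=\sum_a e_a\delta_{z_a}$ with $e_a=\pm1$. Write $\#\mathbf z$ for its number of points, $[\mathbf z]=\sum e_a$ for its charge, and
$$W(\mathbf z)=\prod_{a<b}|z_a-z_b|^{2ge_ae_b}.$$
Configurations $\mathbf u=\sum\epsilon_i\delta_{u_i}$ on $\mathbb T$ are placed on the unit circle, and $\int d\mathbf u=\sum_N\frac1{N!}\sum_{\epsilon}\int_{\mathbb T^N}du$.

For a neutral configuration, $W^{1/2g}$ is the modulus of the Cauchy determinant $\det(1/(z_a^+-z_b^-))$. Expanding it and using $2g<1$ gives
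$$W(\mathbf z)\le C\sum_{\mathcal M}\prod_{\{a,b\}\in\mathcal M}|z_a-z_b|^{-2g},\tag{2.1}$$
where $\mathcal M$ runs over partial matchings. Adding fixed distant charges shows that (2.1) also holds without neutrality, for a bounded number of points in a bounded set.

The same expansion with an exponent $s\in(2g,1)$, together with Hölder's inequality, gives
$$\mathbb E|Y|^{2n}\le C^n(n!)^{2g/s}.\tag{2.2}$$
Define
$$Z_m[h]=\int_{[\mathbf u]=m}\lambda^{\#\mathbf u}\,W(\mathbf u)\,e^{\sum_i\epsilon_ih(u_i)}\,d\mathbf u,\qquad Z_m=Z_m[0].$$
The $Z_m$ are the Fourier coefficients in Theorem 4, and $Z_m[h]=Z_{-m}[-h]$. For $|z|\le1$ put
$$A_z(u)=2g\log(1-ze^{-iu}),\qquad A_{\mathbf z}=\sum e_aA_{z_a},\qquad J_v=i\operatorname{Im}A_{e^{iv}}.$$
Then $J_v(u)=ig\,\mathsf s(u-v)$, where $\mathsf s$ is $2\pi$-periodic, $\mathsf s(t)=\pi-t$ on $(0,2\pi)$, and $\mathsf s(0)=0$.

**Lemma 2.1.**

(a) Suppose $\lambda>0$ and $h_1=\operatorname{Re}h$ is smooth with mean zero. Then $|Z_m[h]|\le Z_m[h_1]\le e^{D(h)}Z_0$, where $D(h)=g^{-1}\sum_{k>0}k|\hat h_1(k)|^2$.

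(b) The function
$$W_D(\mathbf z):=W(\mathbf z)e^{D(A_{\mathbf z})}=W(\mathbf z)\prod_{a,b}|1-z_a\bar z_b|^{-ge_ae_b}$$
is square integrable when the points range over an annulus $0<r_0\le|z|<1$.

(c) Among neutral configurations with given positions on the circle, the alternating ones maximise $W$.

*Proof.* (a) Let $G$ be the Gaussian linear functional of $X$ with $\mathbb E[GX(u)]=h_1(u)$. Its variance is $2D(h)$. With $c$ uniform on $\mathbb T$, expansion in $\lambda$ gives
$$Z_m[h_1]=e^{D(h)}\,\mathbb E\big[e^{-imc-iG}\exp(2\lambda\operatorname{Re}(e^{ic}Y))\big].$$
Take absolute values.

(b) $W_D^2$ is comparable to the weight $W$ of $\mathbf z$ together with opposite charges at the points $1/\bar z_a$. Apply (2.1). Each $z_a$ now occurs at most twice. So each term is bounded by a product of loops $(1-|z_a|)^{-2g}$ and of disjoint paths and cycles in the kernel $|z-z'|^{-2g}$. The loops are integrable and the kernel is Hilbert–Schmidt.

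(c) Order the points cyclically and write $\epsilon_a=H_a-H_{a-1}$. Let $\ell_{ab}=\log|e^{iu_a}-e^{iu_b}|$ and $\ell_{aa}=0$. Summation by parts gives
$$\log W=-g\sum_{a<b}c_{ab}(H_a-H_b)^2,\qquad c_{ab}=\ell_{ab}+\ell_{a+1,b+1}-\ell_{a+1,b}-\ell_{a,b+1}.$$
For adjacent $a,b$ we always have $(H_a-H_b)^2=1$. For other pairs, $c_{ab}>0$ by Ptolemy's theorem. Alternating signs minimise every $(H_a-H_b)^2$. ∎

### 2.2. Proof of Theorem 4

We use the Jack polynomials $P_\kappa$ with parameter $1/g$. By [Ma, VI.10] they satisfy $\prod_{i,j}(1-z_iw_j)^{-g}=\sum_\kappa b_\kappa P_\kappa(z)P_\kappa(w)$ and
$$\frac{b_\kappa}{N!}\int_{\mathbb T^N}P_\kappa\overline{P_{\kappa'}}\prod_{i<j}|z_i-z_j|^{2g}\frac{du}{(2\pi)^N}=\delta_{\kappa\kappa'}\prod_{i=1}^N\frac{f(\kappa_i+g(N-i))}{\Gamma(g)},$$
where $f(t)=\Gamma(t+g)/\Gamma(t+1)$.

Expand the interaction between opposite charges by the first identity and its conjugate. To justify this, place the negative charges at radius $r<1$ and let $r\uparrow1$, using (2.1) and monotone convergence. As in [FLS], for $m\ge0$ and $\zeta=(2\pi\lambda/\Gamma(g))^2$ we obtain
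$$Z_m=\frac{(2\pi\lambda)^m\Gamma(1+gm)}{m!\,\Gamma(1+g)^m}\sum_{n\ge0}\Sigma_n\zeta^n,$$
$$\Sigma_n=\sum_{0\le k_0\le\dots\le k_{n-1}}\ \prod_{i=0}^{n-1}f(k_i+gi)f(k_i+gi+gm).$$
By (2.2), $\mathcal D(\zeta)=\sum\Sigma_n\zeta^n$ is entire of order less than one.

Let $\psi(y,\zeta)$ solve
$$\psi''+gm\psi'=(e^y+\zeta e^{gy})\psi,\qquad\psi(-\infty)=1 .$$
With $t=k+gn$, write
$$\psi=\sum_{k,n\ge0}d_{k,n}\,\zeta^n\,\frac{\Gamma(1+gm)\,e^{ty}}{\Gamma(t+1)\Gamma(t+gm+1)} .$$
The equation becomes $d_{0,0}=1$ and
$$d_{k,n}=d_{k-1,n}+f(t-g)f(t-g+gm)\,d_{k,n-1}.$$
Thus $d_{k,n}$ is the part of $\Sigma_n$ with $k_{n-1}\le k$, and it increases to $\Sigma_n$.

The weights $e^{ty}/(\Gamma(t+1)\Gamma(t+gm+1))$ are log-concave in $t$. As $y\to\infty$ they concentrate in a window of width of order $e^{y/4}$ around $e^{y/2}$. Their sum over $gn+\mathbb N$ is therefore asymptotic to their sum over $\mathbb N$, and is at most a constant times it, uniformly in $n$. By dominated convergence,
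$$\psi(y,\zeta)/\psi(y,0)\to\mathcal D(\zeta).$$

Since $g<\frac12$, the equation has solutions asymptotic to $\exp(\pm2e^{y/2}-\frac y4-\frac{gmy}2)$ for every $\zeta$. Hence $\mathcal D$ is a constant multiple of the Wronskian of $\psi$ with the decaying solution. Its zeros are the eigenvalues of a self-adjoint Sturm–Liouville problem, and they are simple.

Set $r^{2/g}=4e^y/g^2$. Then $e^{gmy/2}\psi$ is the regular radial solution for the operator in Theorem 4, with $\Lambda=-(2/g)^{2-2g}\zeta$. Hadamard's factorisation completes the proof. ∎

Write $x=\lambda^2$ and
$$Q_0(x)=Z_0(\lambda)=\prod_{j\in\mathbb J}(1+x/x_j),\qquad 0<x_{1/2}<x_{3/2}<\cdots.$$
We use the Bohr–Sommerfeld rule, which follows from the Bessel approximation at the origin and the Airy approximation at the turning point [O, Chs. 11–12]. For $m=0$ it says that the zeros $\zeta_j$ satisfy $\int(|\zeta_j|e^{gy}-e^y)_+^{1/2}dy=\pi j+o(1)$. Evaluating this beta integral gives
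$$a\,x_j^\rho=j+o(1),\qquad a=\frac{\Gamma(\xi/2)}{\sqrt\pi\,\Gamma(\rho)}\Big(\frac{2\pi}{\Gamma(g)}\Big)^{2\rho}.\tag{2.3}$$

### 2.3. A screening estimate

**Lemma 2.2.** Let $\#\mathbf z\le k$, $[\mathbf z]=n=\pm1$, $\mathsf d=\min_a(1-|z_a|)>0$ and $\lambda\ge2$. There is $C_k$, independent of $g$, such that
$$\big|Z_n[nJ_v-A_{\mathbf z}]-Z_{-1}[J_0]\,e^{-nA_{\mathbf z}(v)}\big|\le C(\lambda \mathsf d)^{-1/4}(\lambda/\mathsf d)^{C_kg}\,Z_0 .$$

*Proof.* Let $h=h_++h_-$ be smooth with mean zero, split into positive and negative frequencies. Differentiate $Z_m[h+J_v]$ in $v$. Away from the jump, $\partial_vJ_v=ig$. When $v$ passes a charge $\epsilon$, the phase of that charge jumps by $-2i\epsilon\sin\pi g$. That charge acts on the others by the potential $\epsilon\operatorname{Re}A_{e^{iv}}$. So, for each power of $\lambda$,
$$(\partial_v-igm)Z_m[h+J_v]=-2i\lambda\sin(\pi g)\Big(e^{h(v)}Z_{m-1}[h+A_{e^{iv}}]-e^{-h(v)}Z_{m+1}[h-\overline{A_{e^{iv}}}]\Big).$$

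Multiply by $e^{h_+(v)-h_-(v)}$. The first term in the bracket becomes the boundary value of a holomorphic function on the disc. The second becomes that of an antiholomorphic function equal to $Z_{m+1}[h]$ at $0$. By (2.1), the boundary values are attained in $L^1$. Integrate against the Cauchy kernel, integrate by parts on the left, and use Lemma 2.1(a):
$$\big|e^{2h_+(z)}Z_{m-1}[h+A_z]-Z_{m+1}[h]\big|\le\frac C\lambda\Big\|\frac{e^{h_+-h_-}}{1-ze^{-i\,\cdot}}\Big\|_{W^{1,1}(\mathbb T)}e^{D(h)}Z_0 .\tag{2.4}$$
Charge conjugation gives the corresponding estimate for $-A_z$.

To apply this we smooth $J_v$. Put $r=1-\lambda^{-6}$ and $J^r_v=i\operatorname{Im}A_{re^{iv}}$, so that $\|J_v-J_v^r\|_2\le C\lambda^{-3}$. Cauchy–Schwarz and rotation invariance give
$$|Z_m[h\pm J_v]-Z_m[h\pm J^r_v]|\le Z_m[2\operatorname{Re}h]^{1/2}\big((\lambda\partial_\lambda)^2Z_m\big)^{1/2}\|J_v-J^r_v\|_2 .$$
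Theorem 4 gives $(\lambda\partial_\lambda)^2Z_m\le C\lambda^4Z_m$. For $h=0$ or $h=-A_{\mathbf z}$, the smoothing error is therefore at most $C\lambda^{-1}\mathsf d^{-C_kg}Z_0$.

Now use (2.4) to remove the points of $\mathbf z$ one at a time from $Z_n[nJ^r_v-A_{\mathbf z}]$. At every step $h_+(z)=-ng\log(1-rze^{-iv})$. Removing $z_a$ produces the factor $(1-rz_ae^{-iv})^{-2gne_a}$ and lowers the index by $2e_a$. We end with $Z_{-n}[nJ_v^r]$.

All exponentials in (2.4) are bounded above and below by powers $(\lambda/\mathsf d)^{\pm C_kg}$, up to constants. The total variations of $h_\pm$ are $O(\log(\lambda/\mathsf d))$. The Cauchy kernel has $W^{1,1}$ norm $O(1/\mathsf d)$. Undo the smoothing and note that $Z_{-n}[nJ_v]=Z_{-1}[J_0]$. The total error is at most $C(\lambda \mathsf d)^{-1}(\lambda/\mathsf d)^{C_kg}Z_0$.

This proves the lemma when $\lambda \mathsf d\ge1$. When $\lambda \mathsf d<1$, Lemma 2.1(a) bounds each of the two terms separately. ∎

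## 3. The Hamiltonian

### 3.1. Definition

The free field on the cylinder is a stationary Markov process. Its zero mode is a Brownian motion on $\mathbb T$, and its other modes are Ornstein–Uhlenbeck processes. Its $L^2$ space is $\mathcal F\otimes\tilde{\mathcal F}\otimes\ell^2(\mathbb Z)$.

Here $\mathcal F$ is the Fock space of $[a_k,a_l]=2gk\delta_{k+l,0}$, and tildes denote a second copy. On $\ell^2(\mathbb Z)$ let $\mathsf S|n\rangle=|n+1\rangle$. Let $N$ be the total oscillator level and $|0\rangle$ the vacuum. Set
$$\mathcal V_\epsilon(z)=\exp\Big(\epsilon\sum_{k>0}\frac{a_{-k}z^k}k\Big)\exp\Big(-\epsilon\sum_{k>0}\frac{a_kz^{-k}}k\Big),$$
so that
$$\mathcal V_\epsilon(z)\mathcal V_{\epsilon'}(z')=(1-z'/z)^{2g\epsilon\epsilon'}:\!\mathcal V_\epsilon(z)\mathcal V_{\epsilon'}(z')\!:.\tag{3.1}$$
The free Hamiltonian and the interaction $2\int:\!\cos\phi\!:$ are
$$H_0=N+2gn^2,\qquad V=\sum_{\epsilon=\pm1}\int_{\mathbb T}\mathcal V_\epsilon(e^{iv})\tilde{\mathcal V}_\epsilon(e^{-iv})\,\mathsf S^\epsilon\,dv .$$
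The semigroup $U_t=e^{-t(H_0-\mu V)}$ is defined by the Feynman–Kac formula
$$\langle f,U_tf'\rangle=\mathbb E\Big[\overline{f(\phi_0)}f'(\phi_t)\exp\Big(2\mu\int_{[0,t]\times\mathbb T}:\!\cos\phi\!:\Big)\Big].$$

For $g<\frac12$ the integral has all exponential moments [F, JSW]. By hypercontractivity and Hölder's inequality, $U_t$ is bounded and entire in $\mu$. The same estimates show that it is the norm limit of $e^{-sH_0}U_{t-s}$ as $s\downarrow0$, so it is compact. For real $\mu$ it is positivity improving. Hence the lowest eigenvalue $E(\mu)$ of $H_0-\mu V$ is simple and **real analytic on $\mathbb R$**.

The full Hamiltonian $H_{2\pi}(\mu)$ is the direct sum over windings $w\in\mathbb Z$ of $H_0+\frac{w^2}{8g}-\frac1{12}-\mu V_w$. Here $V_w$ is $V$ with an extra factor $e^{i\epsilon wv}$ in the integrand. These factors are phases in the Coulomb gas expansion of $\langle0|U_t|0\rangle$, so the ground state has $w=0$. Other lengths are obtained by scaling. Thus
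$$E_0(2\pi)=E(\mu)-\tfrac1{12},\qquad H_R(\mu)=\frac{2\pi}R\,H_{2\pi}\big(\mu(R/2\pi)^{2-2g}\big).$$

Let $\Psi=\sum\mu^k\Psi_k$ be the ground state for small $\mu$, with $\langle0|\Psi\rangle=1$. Second-order perturbation theory gives, with $\gamma(t)=\Gamma(t)/\Gamma(1-t)$,
$$[\mu^2]E=-2\pi\int_{\mathbb C}|z|^{2g-2}|1-z|^{-4g}d^2z=-2\pi^2\gamma(g)^2\gamma(1-2g).\tag{3.2}$$

### 3.2. The coefficients of the ground state

Let $|\mathbf z\rangle$ be the coherent state obtained by applying $:\!\prod\mathcal V_{e_a}(z_a)\!:$ to the Fock vacuum. Call a vector *admissible* if it is a finite sum of integrals
$$\int|\mathbf z\rangle\otimes|\tilde{\mathbf z}\rangle\otimes|n\rangle\;W(\mathbf z)W(\tilde{\mathbf z})\,\mathfrak m(d\mathbf z,d\tilde{\mathbf z})$$
of the following kind. The configurations have fixed signs, $[\mathbf z]=[\tilde{\mathbf z}]=n$, and their points lie in an annulus $r_0\le|z|<1$. The measure $\mathfrak m$ is complex, and both marginals of $|\mathfrak m|$ have bounded densities. Integrals and limits of vectors are taken componentwise in the Fock basis.

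**Lemma 3.1.** Each $\Psi_k$ is admissible, with at most $k$ points.

*Proof.* The coefficient of $\mu^j$ in $U_1$ is the Dyson integral $\int e^{-t_0H_0}V\cdots Ve^{-t_jH_0}$. By (3.1) it preserves admissibility: it contracts the old points by $e^{-1}$ and adds $j$ points with $\tilde z=\bar z$. Since $\Psi=e^EU_1\Psi$, induction shows that $(1-e^{-H_0})\Psi_k$ is admissible.

Define $(1-e^{-H_0})^{-1}$ to be $0$ on the vacuum. For fixed $n$ it is a function of $N$ of the form $1+O(e^{-N})$. So it equals $\int e^{i\theta N}\kappa_n(d\theta)$ for a finite measure $\kappa_n$. The operator $e^{i\theta N}$ only rotates the points. ∎

**Products of operators.** Below we use operators that are integrals over the circle of finitely many vertex operators. For such an operator $\mathbf A$ and a formal vector $\Phi$, we define $\mathbf A\Phi=\lim_{\tau\downarrow0}\mathbf Ae^{-\tau H_0}\Phi$. We need only the components of
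$$\mathbf Ae^{-\tau H_0}\mathbf Be^{-\tau'H_0}\Phi,$$
where $\Phi$ is admissible and at most one of $\mathbf A,\mathbf B$ is $V$. In the other operators, the left and right positions are separate integration variables.

By (3.1), each component is an integral whose integrand is at most a constant times the product of the left and right weights $W$. Apply (2.1) to both weights and integrate out the circle variables not belonging to $V$. What remains is a product of square integrable functions of $\mathbf z$ and of $\tilde{\mathbf z}$, uniformly in the position of $V$. It is $|\mathfrak m|$-integrable by Cauchy–Schwarz.

The same argument works with $g$ slightly increased, which gives uniform integrability. So these components are continuous up to $\tau=\tau'=0$, and (3.1) may be used on the circle itself.

In particular, Duhamel's formula applied to $U_t\Psi=e^{-tE}\Psi$ gives, order by order,
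$$(H_0-\mu V)\Psi=E\Psi,\qquad E=-\mu\langle0|V\Psi\rangle.\tag{3.3}$$

## 4. The Baxter operator

For configurations $\mathbf u=\sum\epsilon_i\delta_{u_i}$ and $\mathbf v=\sum\eta_j\delta_{v_j}$ on $\mathbb T$, put
$$\mathsf W(\mathbf u)=W(\mathbf u):\!\prod\mathcal V_{\epsilon_i}(e^{iu_i})\!:\,,\qquad\tilde{\mathsf W}(\mathbf v)=W(\mathbf v):\!\prod\tilde{\mathcal V}_{\eta_j}(e^{-iv_j})\!:\,.$$
Let $\sigma(\mathbf u,\mathbf v)=g\sum\epsilon_i\eta_j\mathsf s(u_i-v_j)$. This form is bilinear and antisymmetric. By (3.1),
$$\mathsf W(\mathbf u)\mathsf W(\mathbf u')=e^{i\sigma(\mathbf u,\mathbf u')}\mathsf W(\mathbf u+\mathbf u'),\qquad\tilde{\mathsf W}(\mathbf v)\tilde{\mathsf W}(\mathbf v')=e^{-i\sigma(\mathbf v,\mathbf v')}\tilde{\mathsf W}(\mathbf v+\mathbf v').\tag{4.1}$$
Let $\mathsf C$ be the reflection $a_k\mapsto-a_k$ of $\mathcal F$ alone. Define the formal power series
$$\mathbf Q(\lambda,\tilde\lambda)=\iint\lambda^{\#\mathbf u}\tilde\lambda^{\#\mathbf v}e^{-i\sigma(\mathbf u,\mathbf v)}\,\mathsf W(\mathbf u)\tilde{\mathsf W}(\mathbf v)\,\mathsf C\otimes\Big|\tfrac{[\mathbf u]+[\mathbf v]}2\Big\rangle\Big\langle\tfrac{[\mathbf u]-[\mathbf v]}2\Big|\,d\mathbf u\,d\mathbf v,$$
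where $[\mathbf u]+[\mathbf v]$ is restricted to be even. From now on,
$$\mu=4\sin(\pi g)\lambda\tilde\lambda,\qquad x=\lambda^2,\quad y=\tilde\lambda^2,\quad\nu=xy.$$
With the constant $a$ of (2.3), the definition of $M$ reads $M=2a\nu^{\rho/2}$.

**Proposition 4.1.** We have $\mathbf Q\Psi=Q\Psi$, where $Q=\langle0|\mathbf Q\Psi\rangle$ is a symmetric power series in $x,y$ with $Q(x,0)=Q_0(x)$.

*Proof.* We first compute on coherent states with points in the open disc. Conjugating $\mathbf Q$ by $e^{i\theta N}$ replaces $\mathsf s(u_i-v_j)$ by $\mathsf s(u_i-v_j-2\theta)$. Differentiate at $\theta=0$.

The slope of $\mathsf s$ contributes the factor $-2g[\mathbf u][\mathbf v]$ to $[N,\mathbf Q]$. This cancels $[2gn^2,\mathbf Q]$.

A jump occurs when a left charge $\epsilon$ meets a right charge $\eta$, at a point $t$ say. Call the remaining configurations $\mathbf u,\mathbf v$. The jump contributes to $[H_0,\mathbf Q]$ the integrand
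$$\epsilon\eta\,\mu\;e^{-i\sigma(\mathbf u,\mathbf v)-i\sigma(\epsilon\delta_t,\mathbf v)-i\sigma(\mathbf u,\eta\delta_t)}\,\mathsf W(\mathbf u+\epsilon\delta_t)\tilde{\mathsf W}(\mathbf v+\eta\delta_t)\,\mathsf C .$$
By (4.1), the terms with $\epsilon=\eta$ give $\mu V\mathbf Q$, and those with $\epsilon=-\eta$ give $-\mu\mathbf QV$. The zero modes match: in the first case the ket index increases by $\eta$, and in the second the bra index decreases by $\eta$. Thus $[H_0,\mathbf Q]=\mu[V,\mathbf Q]$.

Apply this to $e^{-\tau H_0}\Psi$, use (3.3), and let $\tau\downarrow0$. We get $(H_0-\mu V-E)\mathbf Q\Psi=0$. The lowest-order coefficient of $\mathbf Q\Psi-Q\Psi$ is then killed by $H_0$ and has no vacuum component. So $\mathbf Q\Psi-Q\Psi=0$.

In $\langle0|\mathbf Q\Psi_k\rangle$ we have $\#\mathbf u\equiv\#\mathbf v\equiv k\pmod 2$, so $Q$ is a series in $x,y$. Exchanging the two Fock spaces turns $\mathbf Q(\lambda,\tilde\lambda)$ into $\mathbf Q(\tilde\lambda,\lambda)$ composed with $\phi\mapsto-\phi$. Both operations fix $\Psi$, so $Q$ is symmetric. ∎

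Put $\kappa=q-q^{-1}$. Define the covector
$$\langle\mathbf T|=\iint\sum_\varsigma(-\kappa\lambda)^{\#\mathbf u}(\kappa\tilde\lambda)^{\#\mathbf v}e^{i\sigma(\mathbf u,\mathbf v)}\langle0|\mathsf W(\mathbf u)\tilde{\mathsf W}(\mathbf v)\mathsf S^{[\mathbf u]}\,d\mathbf u\,d\mathbf v,$$
where $\varsigma$ runs over the step functions $\mathbb T\to\{\pm1\}$ with $d\varsigma=2(\mathbf u-\mathbf v)$. Let $T=\langle\mathbf T|\Psi\rangle$.

**Proposition 4.2.** We have $T(x,y)\,Q(x,y)=Q(q^2x,q^{-2}y)+Q(q^{-2}x,q^2y)$.

*Proof.* In $\langle\mathbf T|\mathbf Q$, fix the total configurations $\mathbf u,\mathbf v$. The zero modes force $[\mathbf u]+[\mathbf v]=0$. Let $\mathbf u',\mathbf v'$ be the parts that come from $\mathbf T$. By (4.1) and bilinearity, the total phase is
$$-\sigma(\mathbf u,\mathbf v)+\sigma(\mathbf u'-\mathbf v',\mathbf u+\mathbf v).$$
Integration by parts gives $\sigma(\frac12d\varsigma,\delta_t)=-\pi g(\varsigma(t)-\bar\varsigma)$. Here $\bar\varsigma$ is the mean of $\varsigma$, and $\varsigma=0$ at jumps. The mean drops out because the total charge is zero.

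So, relative to the integrand of $\langle0|\mathbf Q$, the weight is the trace of a product of $2\times2$ matrices, one for each charge. Rows and columns are indexed by the values of $\varsigma$ before and after the charge. The nonzero entries are:

- $q^{-e\varsigma}$, when a charge $e$ leaves $\varsigma$ unchanged;
- $-\kappa$, when a left charge $\epsilon$ changes $-\epsilon$ to $\epsilon$;
- $\kappa$, when a right charge $\eta$ changes $\eta$ to $-\eta$.

All these matrices have determinant one. Their row sums are $q^{-1}$ for left charges and $q$ for right charges. Thus $(1,1)^{\mathsf T}$ is a common eigenvector, and the trace is $q^{\#\mathbf u-\#\mathbf v}+q^{\#\mathbf v-\#\mathbf u}$. Apply the resulting identity to $\Psi$. ∎

Substitute $y=\nu/x$ and write $Q=\sum\nu^kQ_k(x)$ and $T=\sum\nu^kT_k(x)$. Let $I_L=\frac1{L!}\int_{\mathbb T^L}W$, with signs alternating around the circle, and set $I_L=0$ for odd $L$. Since $\kappa^2<0$,
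$$T_0(-r)=2\sum_L|\kappa|^Lr^{L/2}I_L .$$
This is positive and increasing for $r>0$.

**Proposition 4.3.** The functions $x^kQ_k$ and $x^kT_k$ are entire. For $|x|\ge1$,
$$|Q_k(x)|\le CQ_0(|x|),\qquad|T_k(x)|\le C|x|^CT_0(-|x|).$$
Every Taylor coefficient of $Q$ and of $E$ is real analytic in $g\in(0,\frac12)$.

*Proof.* Let $\mathbf Q^{(j)}$ be the coefficient of $\tilde\lambda^j$ in $\mathbf Q$. On a coherent state of charge $n$, the left integral in $\langle0|\mathbf Q^{(j)}$ is $Z_n[-\sum\eta_iJ_{v_i}-A_{\mathbf z}]$. Apply Lemma 2.1(a) to the left and right integrals, then Lemma 2.1(b) and Cauchy–Schwarz. For admissible $\Phi$ this gives
$$|\langle0|\mathbf Q^{(j)}\Phi\rangle|\le CQ_0(|x|)\int W_D(\mathbf z)W_D(\tilde{\mathbf z})\,d|\mathfrak m|\le CQ_0(|x|).\tag{4.2}$$
Since $\tilde\lambda=\sqrt\nu/\lambda$, the bound on $Q_k$ follows.

For $T$, fix $\mathbf v$ and the positions of the $L$ points of $\mathbf u$. There are at most two choices of $\varsigma$ and of the signs. The left weight is $W(\mathbf u+\mathbf z)$, and this configuration is neutral. Expand its Cauchy determinant along the rows and columns of $\mathbf z$ only. Bound the remaining minors by Lemma 2.1(c).

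After integrating over the positions and dividing by $L!$, we get at most $\sum_{i\le\#\mathbf z}I_{L-i}$ times a fixed square integrable function of $\mathbf z$. The right integral is bounded as before. Multiply by $|\kappa\lambda|^L$ and sum over $L$.

Finally, Lemma 3.1 and (3.3) express each coefficient of $Q$ and $E$ through finitely many integrals over fixed domains. In these, $g$ enters through powers $(1-z/z')^{\pm2g}$ and $|z-z'|^{\pm2g}$, and through bounded analytic factors. The bounds of Section 3.2 are locally uniform for complex $g$ near $(0,\frac12)$, so the integrals are analytic. ∎

## 5. The Bethe equations

For $|\operatorname{Re}s|<1$,
$$\hat K(s):=\int K(t)e^{st}dt=\frac{\sin\omega s}{\sin\pi s}.$$
Since $\rho\omega+\rho\pi=\pi$, we have
$$\hat K(0)=1-2g,\qquad\hat K(\pm\rho)=1,\qquad\hat K'(\rho)=\frac\pi\rho\tan\frac{\pi\xi}2.$$
By convexity, $\hat K<1$ on $(-\rho,\rho)$.

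**Lemma 5.1.** Let $b\ge0$ be locally bounded with $b(t)=o(e^{\rho|t|})$. If $b\le\psi+K*b$ with $\psi\ge0$, then $b\le\sum_{n\ge0}K^{*n}*\psi$.

*Proof.* For every $\varepsilon>0$ we have $b\le\varepsilon\cosh\rho t+C_\varepsilon$. Hence $K^{*n}*b\le\varepsilon\cosh\rho t+C_\varepsilon(1-2g)^n$, so $K^{*n}*b\to0$. Iterate the inequality. ∎

### 5.1. The case ν = 0

By (2.3), the counting function of the $x_j$ is $ar^\rho+O(1)$. Integration by parts gives, with $A=\pi a/\sin\pi\rho$,
$$\log|Q_0(x)|=A\operatorname{Re}x^\rho+O(\log|x|)\qquad(|x|\ge2,\ |\arg x|\le\pi)\tag{5.1}$$
at distance at least $1$ from the zeros. The upper bound holds near the zeros too.

Let
$$F(r)=\frac1\pi\arg Q_0(re^{i\omega})=\sum_l\Theta(\log(r/x_l)).$$
Proposition 4.2 at $y=0$ reads
$$T_0(-r)Q_0(-r)=2|Q_0(re^{i\omega})|\cos\pi F(r).$$
So $F(x_j)$ is a strictly increasing sequence in $\mathbb J$.

In the variable $\log r$, $F$ is the convolution of $K$ with the counting function. By (2.3), the $O(1)$ term in the counting function is asymptotically a rapidly oscillating sawtooth of mean zero. Hence $F(r)=ar^\rho+o(1)$, and $F(x_j)=j$ for large $j$. It follows that
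$$F(x_j)=j\quad\text{for all }j\in\mathbb J.\tag{5.2}$$

At the points where $F(r)$ is an integer, (5.1) gives
$$T_0(-r)\ge r^{-C}\exp\big(Ar^\rho(\cos\rho\omega-\cos\rho\pi)\big).\tag{5.3}$$
Between consecutive such points $r^\rho$ changes by $O(1)$. By monotonicity, (5.3) holds for all large $r$.

### 5.2. General ν

Put $x_j(\nu)=x_je^{\delta_j}=\sqrt\nu\,e^{\theta_j}$. In the variables $(\delta,\nu)$, equations (1.1) extend analytically to $\nu=0$. There $\delta=0$ is a solution, by (5.2). Define
$$K_{jl}=K(\log(x_j/x_l)),\qquad D_j=\sum_lK_{jl},\qquad\mathcal B_\alpha=\{\delta:\sup_jj^\alpha|\delta_j|<\infty\}.$$
The weighted spaces and the maximum principle below follow Avila's treatment of the massless equations [A].

**Proposition 5.2.** Equations (1.1) have a real solution $\delta(\nu)\in\mathcal B_{1/2}$ that is real analytic on $[0,\infty)$, with $\delta(0)=0$. For each $\alpha\in(0,2)$ it is holomorphic near $\nu=0$ with values in $\mathcal B_\alpha$. It is the only real solution with $\delta_j\to0$.

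*Proof.* *Uniqueness.* Suppose two solutions differ. Choose $j$ maximising $|\delta_j-\delta'_j|$, say with $\delta_j>\delta_j'$. Every term of the $j$-th equation is at least as large for $\delta$ as for $\delta'$, and some are strictly larger. This is a contradiction. The same argument shows that the linearised equations are injective on sequences tending to zero.

*Local existence.* Riemann sums and (2.3) give $D_j\sim\rho j$ and
$$D_j^{-1}\sum_lK_{jl}(j/l)^\alpha\to\hat K(\rho(1-\alpha))<1\qquad(0<\alpha<2).$$
The sum $\sum_l\Theta(-\theta_j-\theta_l)$ is $O(j^{-1/\rho})$. So the equations, with the $j$-th divided by $D_j$, define an analytic map into $\mathcal B_\alpha$ near every real $\delta\in\mathcal B_\alpha$ and $\nu\ge0$.

By the displayed limit, the derivative in $\delta$ is the identity plus a strict contraction plus a finite-rank operator. Being injective, it is invertible. The implicit function theorem applies.

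*Continuation.* For a solution with $\nu>0$, define
$$n(\theta)=\sum_l(\mathbf 1_{\theta>\theta_l}-\mathbf 1_{\theta<-\theta_l}),\qquad\mathcal Z=K*n,$$
$$\mathsf b=n-\mathcal Z,\qquad\mathsf r=n-M\sinh\rho\theta .$$
The function $\mathcal Z$ is odd and increasing, and (1.1) says $\mathcal Z(\theta_j)=j$. So $\theta_j>0$, $n$ is the nearest integer to $\mathcal Z$, and $|\mathsf b|\le\frac12$.

We have $\mathsf r=\mathsf b+K*\mathsf r$. Also $\mathsf r=o(e^{\rho|\theta|})$, by (2.3) and $M=2a\nu^{\rho/2}$. Lemma 5.1 gives
$$|\mathsf r|\le\frac1{4g},\qquad\mathsf r=\sum_{k\ge0}K^{*k}*\mathsf b.\tag{5.4}$$
Thus $\delta$ is bounded in $\mathcal B_1$, locally uniformly in $\nu>0$. Bounded sets of $\mathcal B_1$ are precompact in $\mathcal B_{1/2}$, so the branch continues to all $\nu$. ∎

Since $\sum1/x_j<\infty$, the function
$$S(\nu)=\sum_{j,l}\Theta(-\theta_j-\theta_l)$$
is real analytic on $[0,\infty)$. For small $\nu$,
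$$S=\sum_{n\ge1}\frac{(-1)^{n-1}\sin n\omega}{\pi n}\,\nu^n\Big(\sum_jx_j(\nu)^{-n}\Big)^2.\tag{5.5}$$

## 6. Proof of Theorem 2

### 6.1. The eigenvalue of the Baxter operator

**Lemma 6.1 (rigidity).** Let $P$ be entire with $|P(x)|\le CQ_0(|x|)$. Suppose that
$$\Upsilon(x)=\frac{P(q^2x)+P(q^{-2}x)-T_0(x)P(x)}{Q_0(x)}$$
is entire, and that $|\Upsilon(-r)|\le r^CT_0(-r)$ for large $r$. Then $P$ is a constant multiple of $Q_0$.

*Proof.* *Step 1: polynomial growth.* Put $\Phi(x)=P(x)e^{-Ax^\rho}$ for $|\arg x|\le\pi$. Solve the displayed equation for $P(-r)$, and use (5.1) and (5.3). This gives
$$|\Phi(re^{\pm i\pi})|\le C(1+r)^C\big(1+|\Phi(re^{i\omega})|+|\Phi(re^{-i\omega})|\big).\tag{6.1}$$
The indicator $\mathsf h(\varphi)=\limsup r^{-\rho}\log|\Phi(re^{i\varphi})|$ is $\rho$-trigonometrically convex [L]. It satisfies $\mathsf h(\pi)=\mathsf h(-\pi)$ and $\mathsf h(\varphi)\le A(1-\cos\rho\varphi)$.

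Suppose $\mathsf h(\pi)>0$. By (6.1) and symmetry we may assume $\mathsf h(\omega)\ge\mathsf h(\pi)$. Since $\sin\rho\omega=\sin\rho\pi$, trigonometric convexity gives
$$\mathsf h(\varphi)\ge\mathsf h(\pi)\frac{\sin\rho\varphi}{\sin\rho\pi}\qquad(0<\varphi<\omega).$$
This contradicts the quadratic upper bound as $\varphi\downarrow0$. Therefore $b(t)=\log^+|\Phi(e^{t\pm i\pi})|$ is $o(e^{\rho|t|})$.

Since $\rho<1$, the Poisson inequality for $\log^+|\Phi|$ holds in the two strips $0<\pm\operatorname{Im}\log x<\pi$. The Poisson kernel from height $\pi$ to height $\omega$ is exactly $K$. On the positive axis $\Phi$ grows at most polynomially. So (6.1) gives
$$b\le C(1+|t|)+K*b.$$
By Lemma 5.1, $b=O(1+|t|)$. The Poisson inequality now shows that $\Phi$ has polynomial growth everywhere. By (5.1), so does $f=P/Q_0$, at distance at least $1$ from the points $-x_j$.

*Step 2: the residues vanish.* Write the residue of $f$ at $-x_j$ as $x_jc_j$. Regularity of $\Upsilon$ at that point means
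$$2\pi D_jc_j=i\big(f(x_je^{i\omega})-f(x_je^{-i\omega})\big).\tag{6.2}$$
Thus $c_j=O(x_j^{\alpha-\rho})$ for some non-integer $\alpha>0$. For any such $\alpha$, Step 1 and Liouville's theorem give
$$f(x)=\text{polynomial}+\sum_j\frac{x_jc_j(-x/x_j)^{\lceil\alpha\rceil}}{x+x_j}.$$
The series is $O(|x|^\alpha)$ in the sector $|\arg x|\le\omega'=(\omega+\pi)/2$. Since $f$ is bounded on the positive axis, the polynomial has degree less than $\alpha$.

By Phragmén–Lindelöf between the positive axis and the rays $\pm\omega'$, we get $f=O(|x|^{\alpha\omega/\omega'})$ on the rays $\pm\omega$. By (6.2), we may replace $\alpha$ by any non-integer exponent greater than $\alpha\omega/\omega'$.

Iterating, we reach $\alpha<\rho$. Then $c_j\to0$ and $f=f(0)-\sum_lc_l\,x/(x+x_l)$. Now (6.2) reads $D_jc_j=\sum_lK_{jl}c_l$. The maximum principle gives $c_j=0$ for all $j$. ∎

**Proposition 6.2.** There is a power series $\mathcal N(\nu)=1+O(\nu)$ such that $Q=\mathcal N(\nu)Q^B$, where
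$$Q^B=\prod_j\Big(1+\frac x{x_j(\nu)}\Big)\Big(1+\frac y{x_j(\nu)}\Big).$$

*Proof.* Define $T^B$ from $Q^B$ by the relation in Proposition 4.2. Equations (1.1) imply that $T^B$ has no poles at $x=-x_j(\nu)$. So its coefficients $T^B_k$ are holomorphic for $x\ne0$.

We check that $Q^B_k$ and $T^B_k$ obey the bounds needed in Lemma 6.1. For small complex $\nu$ we have $\delta_j=O(j^{-3/2})$ uniformly. Hence $|Q^B|\le CQ_0(|x|)$ for $|x|\ge1$.

For large $|x|$, we also have $|Q^B|\asymp|Q_0|$ outside the discs with centres $-x_j$ and radii $x_j/(10j)$. On each disc $x^\rho$ varies by $O(1)$. By (5.1) and (5.3), $|T^B|\le|x|^CT_0(-|x|)$ on the boundaries of the discs and on the negative axis between them. The maximum principle extends this bound into the discs. Cauchy's estimates in $\nu$ transfer both bounds to the coefficients.

Now argue by induction. Suppose $Q-\mathcal NQ^B$ is divisible by $y^k$ for some polynomial $\mathcal N$. This holds for $k=1$ with $\mathcal N=1$. By symmetry the difference is divisible by $(xy)^k$, so its $\nu^k$-coefficient $P(x)$ is entire.

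Subtracting the two Baxter relations shows that $P$ satisfies the equation of Lemma 6.1 with $\Upsilon=T_k-T_k^B$. Proposition 4.3 supplies the remaining bounds. So $P$ is a multiple of $Q_0$, and it can be absorbed into $\mathcal N$. ∎

### 6.2. The energy

It remains to show $E=-2S$. Both sides are real analytic for $\mu\ge0$, so it suffices to compare Taylor series. Write $E=\sum E^{(k)}\nu^k$ and $S=\sum S^{(k)}\nu^k$.

By Proposition 6.2, the Taylor coefficients of $\sum_jx_j(\nu)^{-n}$ are constant multiples of Taylor coefficients of $\log Q$. By (5.5) and Proposition 4.3, both $S^{(k)}$ and $E^{(k)}$ are analytic in $g\in(0,\frac12)$. **We may therefore fix $k$ and assume that $g$ is as small as we like.**

*First order.* We have
$$\sum_j 1/x_j=\mathbb E|Y|^2=4\pi^2\,\Gamma(1-2g)/\Gamma(1-g)^2.$$
Then (3.2), (5.5) and the reflection formula give
$$E^{(1)}=-2S^{(1)}\ne0.\tag{6.3}$$

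*Large $x$, from the operator.* Let $\lambda\to+\infty$, with $\tilde\lambda=\mu/(4\lambda\sin\pi g)$. Expand $Q=\sum_j\tilde\lambda^j\langle0|\mathbf Q^{(j)}\Psi\rangle$ up to order $\mu^{2k}$.

- For $j=0$, the left integral is $Z_0[-A_{\mathbf z}]$. It is holomorphic in the $z_a$ and invariant under their joint rotation, so it equals $Z_0$. This term is $Q_0(x)$.
- The terms $j\ge2$ are $O(\lambda^{-2}Q_0)$, by (4.2).
- For $j=1$, only $n=\pm1$ contributes. The right charge is $-n$, and the left integral is $Z_n[nJ_v-A_{\mathbf z}]$. The factor $e^{-nA_{\mathbf z}(v)}$ in Lemma 2.2 is the vacuum component of $\mathcal V_{-n}(e^{iv})|\mathbf z\rangle$. For small $g$, the function $W(\mathbf z)\mathsf d^{-1/4-C_{2k}g}$ is square integrable. So this term is $\tilde\lambda Z_{-1}[J_0]\langle0|V\Psi\rangle+O(\lambda^{-6/5}Q_0)$.

Put $\chi(x)=Z_{-1}[J_0]/(4\lambda\sin(\pi g)Z_0)$, which is $O(x^{-1/2})$. By (3.3), for $1\le i\le k$,
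$$\ell_i(x):=[\nu^i]\log Q=-E^{(i)}\chi(x)+O(x^{-3/5}).\tag{6.4}$$

*Large $x$, from the roots.* Let $\delta^{(i)}=[\nu^i]\delta$. It lies in $\mathcal B_\alpha$ for every $\alpha<2$. Proposition 6.2 gives
$$\ell_i(x)=\sum_j\delta_j^{(i)}\frac{x_j}{x+x_j}+O(1/x).\tag{6.5}$$
The additive constant vanishes because $\ell_i(x)\to0$ by (6.4). The terms nonlinear in $\delta$ are $O(x^{-1}\sum j^{-3}x_j)=O(1/x)$.

Let $(\mathcal L\delta)_j=\sum_lK_{jl}(\delta_j-\delta_l)$. Subtract (5.2) from (1.1) and sum over $j$. The nonlinear remainder of $\Theta(\theta_j-\theta_l)$ is antisymmetric in $(j,l)$. It is bounded by $CK_{jl}(|\delta_j|^2+|\delta_l|^2)$, which is summable, so its total is zero. Therefore
$$S^{(i)}=\sum_j(\mathcal L\delta^{(i)})_j,$$
with absolute convergence.

Insert the factor $x_j^{-\varepsilon}$ and use the symmetry of $\mathcal L$. The double sum converges absolutely for each small $\varepsilon>0$. Integration by parts against the counting function $ar^\rho+O(1)$ gives
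$$\sum_lK_{jl}(x_j^{-\varepsilon}-x_l^{-\varepsilon})=a\rho\,x_j^{\rho-\varepsilon}\big(1-\hat K(\rho-\varepsilon)\big)+O(\varepsilon).$$
Together with the Mellin transform of (6.5), this yields
$$S^{(i)}=a\rho\hat K'(\rho)\lim_{\varepsilon\downarrow0}\varepsilon\sum_j\delta^{(i)}_jx_j^{\rho-\varepsilon}=a\rho\hat K'(\rho)\frac{\sin\pi\rho}\pi\lim_{\varepsilon\downarrow0}\varepsilon\int_1^\infty x^{\rho-\varepsilon-1}\ell_i(x)\,dx .$$

For small $g$ we have $\rho<3/5$, so the error in (6.4) does not contribute to this limit. Hence $S^{(k)}E^{(1)}=S^{(1)}E^{(k)}$. By (6.3), $E^{(k)}=-2S^{(k)}$.

Thus $E_0(2\pi)=-\frac1{12}-2S$. Proposition 5.2 and scaling give Theorem 2, except for the Destri–de Vega form, which is derived next. ∎

## 7. The Destri–de Vega equation and proof of Theorem 1

We use $n,\mathcal Z,\mathsf b,\mathsf r$ from Section 5.2. Consider the quadratic form
$$\mathcal Q_u[f]=\iint_{\theta>u>\theta'}K'(\theta-\theta')f(\theta)f(\theta')\,d\theta\,d\theta'+\tfrac12(K*f)(u)^2 .$$
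It satisfies $\partial_u\mathcal Q_u[f]=-(f-K*f)(u)\,(K*f)'(u)$.

Direct integration gives $\mathcal Q_0[n]=S$. Also $\partial_u\mathcal Q_u[n]=-\mathsf b\mathcal Z'=\frac12(\mathsf b^2)'$, and $\mathsf b(0)=0$. Hence
$$\mathcal Q_u[n]=S+\tfrac12\mathsf b(u)^2.$$

Insert $n=M\sinh\rho\theta+\mathsf r$ and let $u\to+\infty$. There are three contributions.

- The term $\mathcal Q_u[M\sinh\rho\theta]$ is constant in $u$. At $u=0$ it equals $\frac{\rho M^2}2\int_0^\infty tK(t)\sinh\rho t\,dt=\frac{\rho M^2}4\hat K'(\rho)=\pi p$.
- The cross term of $\mathsf r$ with $e^{\pm\rho\theta}$ is $O(e^{\pm\rho u})$, by (5.4). For the plus sign its derivative is $-\rho e^{\rho u}\mathsf b(u)$. So the cross terms give $-\frac{\rho M}2\int_{-\infty}^ue^{\rho\theta}\mathsf b\,d\theta+o(1)$.
- The function $\mathcal Z-M\sinh\rho\theta=K*\mathsf r$ has bounded derivatives, so $\mathcal Z$ equidistributes modulo one. Thus $\mathsf b(u+\cdot)\to0$ and $\mathsf b^2(u+\cdot)\to\frac1{12}$ in the weak-* sense. By (5.4), $\mathsf r(u+\cdot)\to0$ in the same sense, and so $\mathcal Q_u[\mathsf r]\to0$.

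Average over $u>0$ with density $2\varepsilon ue^{-\varepsilon u^2}$, and let $\varepsilon\downarrow0$. This gives
$$E_0(2\pi)=-2S-\tfrac1{12}=-2\pi p+\rho M\lim_{\varepsilon\downarrow0}\int e^{\rho\theta-\varepsilon\theta^2}\mathsf b(\theta)\,d\theta.\tag{7.1}$$

Put $t=\rho\theta$, $\mathsf Z(t)=2\pi\mathcal Z(\theta)$ and $L_\pm=\log(1+e^{\pm i\mathsf Z})$. On the real line, $2\pi i\,\mathsf b=L_--L_+$. In the variable $t$, the kernel $\sum_{k\ge1}K^{*k}$ becomes
$$G(t)=\int\frac{e^{ikt}\sinh(\pi(1-\xi)k/2)}{2\sinh(\pi\xi k/2)\cosh(\pi k/2)}\,\frac{dk}{2\pi}.$$

Fix $0<\eta<\pi\xi/2$. Since $\operatorname{Re}K>0$ for $|\operatorname{Im}\theta|\le\pi g$, we have $\operatorname{Im}\mathsf Z>0$ for $0<\operatorname{Im}t\le\eta$. In that strip $\mathsf Z-MR\sinh t$ is bounded uniformly in $M$, by (5.4). So we may shift contours in (5.4) and (7.1). After scaling we obtain, for all $R$ and $|\operatorname{Im}t|\le\eta$,
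$$i\mathsf Z(t)=iMR\sinh t-\int_{\mathbb R+i\eta}G(t-t')L_+(t')\,dt'+\int_{\mathbb R-i\eta}G(t-t')L_-(t')\,dt',\tag{7.2}$$
$$E_0(R)=-pR-\frac M\pi\operatorname{Im}\int_{\mathbb R+i\eta}e^tL_+(t)\,dt.\tag{7.3}$$
These are the Destri–de Vega equations.

Now let $\ell=MR\to\infty$. Put $w(t)=e^{i\ell\sinh t}$ and $\varepsilon=e^{-\ell\sin\eta}$. Iterating (7.2) twice gives, on $\mathbb R+i\eta$,
$$L_+=w-\tfrac12w^2-w\,(G*w)+w\,(G*w^{-1})+O(\varepsilon^2|w|).$$
The convolutions are taken on the contours in (7.2). We integrate each term against $e^t$.

The first term gives $2i\mathsf K_1(\ell)$. The second and third give $O(e^{-2\ell})$, after moving their contours to $\operatorname{Im}t=\pi/2$. With $u=t-t'$, the fourth gives
$$2\int_{\mathbb R+2i\eta}G(u)\,e^{u/2}\,\mathsf K_1\big(-2i\ell\sinh\tfrac u2\big)\,du .$$
The Fourier transform of $G(u)-\rho^{-1}K(u/\rho)$ decays like $e^{-2\pi\xi|k|}$. So the first singularity of $G$ in the upper half-plane is the simple pole at $u=i\pi\xi$, with residue $1/(2\pi i)$. Moving the contour slightly past this pole gives
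$$2e^{i\pi\xi/2}\mathsf K_1(m_1R)+O(e^{-(m_1+c)R}).$$
For $\eta$ close to $\pi\xi/2$, the remainder $O(\varepsilon^3)$ is also $O(e^{-(m_1+c)R})$. Substituting in (7.3) proves Theorem 1. ∎

## 8. Proof of Theorem 3

We use Nelson's symmetry on the torus. The Feynman–Kac formula for traces and Poisson summation in $n$ give
$$\operatorname{tr}e^{-LH_R}=Z_{\rm free}(L/R)\;\mathbb E\exp\Big(2\mu\int:\!\cos\phi\!:\Big).$$
Here $\phi$ is the circle-valued free field on the $R\times L$ torus. With $\eta_D$ the Dedekind function (see [DMS, Ch. 10]),
$$Z_{\rm free}(s)=(4gs)^{-1/2}\eta_D(is)^{-2}\sum_{w,w'\in\mathbb Z}e^{-\pi(sw^2+w'^2/s)/4g}.$$
Both factors are finite and symmetric in $R$ and $L$.

Put $\mathcal E_R=-E_0(R)-pR$. By Theorem 1, $\mathcal E_R=e^{-m_*R+o(R)}>0$ for large $R$. Let
$$\tau(R,L)=\log\sum_ie^{-L(E_i(R)-E_0(R))}.$$
This is nonnegative and decreasing in $L$. The symmetry says
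$$\tau(R,L)+L\mathcal E_R=\tau(L,R)+R\mathcal E_L.\tag{8.1}$$
Hence, for large $R$ and $L\ge R$,
$$\tau(L,L)\le\tau(R,L)+L\mathcal E_R\le\tau(R,R)+L\mathcal E_R.\tag{8.2}$$

*The vacua.* Iterate (8.2) with $L\le2R$. The errors are summable, so $\tau(R,R)$ converges to a limit $\log d$.

Let $y_i=e^{-R(E_i(R)-E_0(R))}$. Taking $L=2R$ in (8.2) shows that $\sum y_i$ and $\sum y_i^2$ both tend to $d$. Thus $\sum y_i(1-y_i)\to0$. It follows that $d$ is an integer, that $y_{d-1}\to1$, and that
$$\Delta(R):=\sum_{i\ge d}y_i\to0.$$
Taking $L=e^{m_*R/2}$ in (8.2) then forces $L(E_{d-1}(R)-E_0(R))\to0$. This is the first claim.

*Exponential decay.* Use (8.2) with $L=2R$ again, together with the first claim. We get
$$\Delta(2R)\le\Delta(R)^2+e^{-cR}.$$
Since $\Delta\to0$, induction over dyadic intervals gives $\Delta(R)\le e^{-c'R}$ for large $R$.

*The size of the gap.* Let $L=\sqrt R$ or $L=2\sqrt R$. Then
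$$e^{\tau(L,R)}\le d+\Delta(L)^{R/L}\le d+e^{-c'R}.$$
By (8.1) and the first claim,
$$\Sigma(L):=\sum_{i\ge d}e^{-L(E_i(R)-E_0(R))}\le CR\,\mathcal E_L+e^{-cR}=e^{-m_*L+o(L)}.$$
Hence $\liminf(E_d-E_0)\ge m_*$.

If $d=1$, then (8.1) and $\tau(L,R)\ge0$ give the matching lower bound $\Sigma(L)\ge e^{-m_*L+o(L)}$. Finally,
$$\Sigma(2\sqrt R)\le e^{-\sqrt R\,(E_1-E_0)}\,\Sigma(\sqrt R),$$
so $\limsup(E_1-E_0)\le m_*$. ∎
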